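\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sub}{\subseteq}
\newcommand{\ztop}{\zeta_{\mathrm{top}}}

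\begin{document}

\title{Zeta functions of nilpotent algebras at zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Rossmann's conjecture, in both its $p$-adic and its topological form, on the behaviour at zero of the zeta functions that count subalgebras or ideals of a nilpotent algebra, or submodules under a nilpotent algebra of matrices. It follows from a congruence: over any compact discrete valuation ring with $q$ residue classes, the number of subobjects of index $q^n$ tends $p$-adically to a limit that depends only on $q$ and the rank. The proof partitions the subobjects by their leading terms, so that each fiber becomes linear once a section is chosen. The same limit is obtained for nilpotent groups at every prime, and for solvable and simple Lie algebras. We also disprove the semi-simplification conjecture, as well as the predictions for the degree and the zeros of topological submodule zeta functions.
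\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Grunewald, Segal, and Smith \cite{GSS} introduced zeta functions that count the subgroups of a nilpotent group and the subalgebras or ideals of an algebra. Let $\OO$ be the valuation ring of a $p$-adic field, with residue field $\F_q$, and let $M$ be an $\OO$-algebra that is free of rank $d$. If $a_n$ is the number of subalgebras, or of ideals, of index $q^n$, then
\[
\zeta_M(s) = \sum_{n \geq 0} a_n q^{-ns}
\]
is a rational function of $q^{-s}$. The same holds for submodules invariant under an algebra of matrices. The general formulas for these functions \cite{dSG} pass through a resolution of singularities, and it is hard to tell from them which candidate poles are really there.

On the basis of extensive computations, Rossmann \cite[Conjecture~IV]{Ros1} predicted that in the nilpotent case the leading term at $s = 0$ does not depend on the algebra at all:
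\begin{equation}\label{eq:conj}
\zeta_M(s) \prod_{i=0}^{d-1} (1 - q^{i-s}) \Big|_{s=0} = 1.
\end{equation}
The topological form of the conjecture concerns $\ztop(s)$, a limit of the local zeta functions as $q \to 1$. It says that $\ztop(s)$ has a simple pole at zero with residue $(-1)^{d-1}/(d-1)!$; see also the survey \cite{Ros3}. The conjecture has been confirmed where explicit formulas are available, for instance for a single nilpotent matrix at almost all places \cite{Ros2} and for certain families of Lie rings of class two \cite{Voll2}. As far as we know, even the existence of the pole was open in general.

In this paper we shall prove both forms of the conjecture. They are derived from the following congruence (Theorem~\ref{thm:main}), in which $c$ is the nilpotency class:
\begin{equation}\label{eq:cong}
a_n \equiv \frac{1}{(1-q)(1-q^2) \cdots (1-q^{d-1})} \pmod{q^{j}} \qquad \text{for } n \geq 6cd^2 j.
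\end{equation}
No prime is excluded and the bound is independent of the ramification. The congruence even holds over $\F_q[[t]]$, where the rationality of $\zeta_M$ is not known in general. There are three steps.
\begin{itemize}
\item \emph{Step 1.} We attach a leading term to each subobject. The subobjects with a given leading term are parametrized by a finite module of derivations, so their number is a power of $q$.
\item \emph{Step 2.} If the operations of $M$ are divisible by a high power of the uniformizer, then these modules are large. This gives the congruence for such $M$, nilpotent or not.
\item \emph{Step 3.} A nilpotent $M$ contains a subobject $M'$ to which Step~2 applies. Nilpotency forces the modules of Step~1 to be large for all subobjects of large index that are not contained in $M'$.
\end{itemize}

The strategy resembles that of Yin's extension \cite{Yin} of Hrushovski--Kazhdan integration \cite{HK} to valued fields with a section. There a definable set is mapped to the sort of leading terms in such a way that the fiber over $t$ is definable in a simpler theory, once the point $\sn(t)$ given by the section is named. The fibers are measured in the simpler theory and the results are summed formally. For us the simpler theory is that of modules, and the formal sum is a $p$-adic one.

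Several other ideas have precedents. Evaluating a zeta function outside its domain of convergence by $p$-adic summation is the method of Gonz\'alez-S\'anchez, Jaikin-Zapirain, and Klopsch \cite{GJK}, who used it to show that certain representation zeta functions vanish at $-2$. The description of complements by derivations is classical, and linearization at half the precision is the mechanism of Hensel's lemma. One may also view \eqref{eq:cong} as a limiting form of the congruences of Kulakoff and Hall for the number of subgroups of a finite $p$-group \cite{Hall}.

The method applies in two further situations. The same $p$-adic limit holds for subgroups and normal subgroups of torsion-free nilpotent groups, including the primes at which no Lie correspondence is available. It also holds for subalgebras of solvable and of simple Lie algebras, so that \eqref{eq:conj} is true for every $\mathfrak{sl}_n(\Z_p)$. On the other hand, three related predictions turn out to be false: the semi-simplification conjecture \cite[Conjecture~E]{Ros2} and, for submodule zeta functions, the statements on the degree and the zeros of $\ztop$ in \cite[Conjectures~I, III]{Ros1}.

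In \S\ref{sec:prelim} we fix the terminology and state the results that will be quoted. Step~1 occupies \S\ref{sec:lt}. Steps~2 and~3 are carried out in \S\ref{sec:main}, where both forms of the conjecture are deduced. Lie algebras and groups are treated in \S\ref{sec:groups}, and the counterexamples in \S\ref{sec:false}.

\section{Preliminaries on subobject zeta functions}\label{sec:prelim}

\begin{nota}
Throughout, $\OO$ is a compact discrete valuation ring with uniformizer $\varpi$, fraction field $K$, and residue field $\F_q$ of characteristic $p$. For a finite $\OO$-module $X$ we write $\ell(X)$ for its length and $e(X)$ for the least $e \geq 0$ with $\varpi^e X = 0$. By considering cyclic direct summands we see that
\begin{equation}\label{eq:hom}
\ell(\Hom(X, Y)) \geq \min\{e(X), e(Y)\}.
\end{equation}
Set $\gamma_d = \prod_{i=1}^{d-1}(1-q^i)^{-1}$. This rational number is a unit of $\Z_p$, and all congruences are taken in $\Z_p$.
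\end{nota}

\begin{defn}
A \emph{structure} of rank $d \geq 1$ is a free $\OO$-module $M$ of rank $d$ together with a family of \emph{operations}, each of which is a linear map $M \to M$ or a bilinear map $M \times M \to M$. A \emph{substructure} is a submodule of finite colength that is closed under the operations; it is again a structure of rank $d$. Let $a_n(M)$ be the number of substructures of colength $n$, and put
\[
Z_M(T) = \sum_{n \geq 0} a_n(M) T^n, \qquad \zeta_M(s) = Z_M(q^{-s}).
\]

We call $M$ \emph{nilpotent of class at most $c$} if there are submodules $M = M_1 \supseteq \cdots \supseteq M_{c+1} = 0$ such that every operation takes its value in $M_{i+1}$ whenever one of its arguments lies in $M_i$. We call $M$ \emph{$r$-flat} if all operations take their values in $\varpi^r M$. If $M$ is $r$-flat then so is $\varpi M$.
\end{defn}

\begin{conv}
By the \emph{standard cases} we mean the following three. To count the subalgebras of a not necessarily associative algebra, take its multiplication as the only operation. To count its ideals, take all left and right multiplications. To count the submodules invariant under an algebra of endomorphisms, take these endomorphisms. In each case a nilpotent algebra gives a nilpotent structure.
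\end{conv}

In the standard cases $Z_M(T)$ is rational if $K$ has characteristic zero; see \cite{GSS} and \cite{Ros1}. The dependence on $\OO$ is described as follows.

\begin{thm}[{\cite{dSG}, \cite[\S 5]{Ros1}}]\label{thm:denef}
Let $M$ be given over the ring of integers $\mathfrak o$ of a number field, in one of the standard cases. There are finitely many separated $\mathfrak o$-schemes $V_i$ of finite type and functions $W_i \in \Q(X, T)$ with the following properties.
\begin{enumerate}
\item For almost all primes $\mathfrak p$ and the valuation ring $\OO$ of any finite extension of the completion at $\mathfrak p$, we have $Z_{M \otimes \OO}(T) = \sum_i \# V_i(\F_q) \, W_i(q, T)$.
\item Each $W_i$ is a Laurent polynomial divided by a product of factors $1 - X^a T^b$ with $(a, b) \neq (0, 0)$.
\item The expansion of $(1 - X^{-1})^d W_i(X, X^{-s})$ in powers of $X - 1$ lies in $\Q(s)[[X-1]]$.
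\end{enumerate}
If $w_i(s)$ is the constant term of this expansion, then $\ztop(s) = \sum_i \chi(V_i(\C)) \, w_i(s)$ is independent of the choice of such data.
\end{thm}

The function $\ztop$ is the \emph{topological zeta function} of $M$. Its construction goes back to Denef and Loeser \cite{DL}.

Let $b_n$ be the number of all submodules of $\OO^d$ of colength $n$. It is well known that
\begin{equation}\label{eq:ab}
Z_{\OO^d}(T) = \sum_n b_n T^n = \prod_{i=0}^{d-1} (1 - q^i T)^{-1}.
\end{equation}

\begin{lem}\label{lem:ab}
We have $b_n \equiv \gamma_d \pmod{q^{n+1}}$. If $M$ is $r$-flat then $a_n(M) = b_n$ for $n \leq r$.
\end{lem}
\begin{proof}
The coefficient of $T^\nu$ in $\prod_{i=1}^{d-1}(1 - q^iT)^{-1}$ is divisible by $q^\nu$. The sum of these coefficients over $\nu \leq n$ is $b_n$, and their full $p$-adic sum is $\gamma_d$. For the second assertion, a submodule of colength at most $r$ contains $\varpi^r M$, and hence all values of the operations.
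\end{proof}

\begin{lem}\label{lem:abel}
Let $F = \sum_n f_n T^n \in \Q[[T]]$ be a rational function such that $f_n \to 0$ in $\Q_p$. Then $F$ has no pole at $T = 1$, and $F(1)$ is the $p$-adic sum $\sum_n f_n$.
\end{lem}
\begin{proof}
Write $F = F_1/F_2$ with coprime $F_1, F_2 \in \Q[T]$. Evaluation at $1$ is a homomorphism on the ring of power series over $\Q_p$ whose coefficients tend to zero. Hence $F_1(1) = F_2(1) \sum_n f_n$. Since $F_1$ and $F_2$ have no common zero, $F_2(1) \neq 0$.
\end{proof}

\section{Leading terms and linear fibers}\label{sec:lt}

In this section $M$ is any structure of rank $d$. Bilinear operations are written as products.

\begin{defn}
The \emph{depth} of a substructure $\Lambda$ is $m = e(M/\Lambda)$. Suppose that $m \geq 2$, and put $k = \lceil m/2 \rceil$ and $N = \varpi^k M$. The \emph{leading term} of $\Lambda$ is
\[
\lt(\Lambda) = (m, \, \Lambda + N, \, \Lambda \cap N).
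\]
The nonempty fibers of $\lt$ are called \emph{cells}. We fix a section $\sn$ of $\lt$, that is, a member $\sn(t)$ of each cell $\lt^{-1}(t)$.
\end{defn}

A substructure of colength $n$ has depth at least $n/d$. All members of a cell have the same colength. If $M'$ is a submodule containing $N$, then either all or none of them are contained in $M'$.

\begin{nota}
Given a cell $\lt^{-1}(t)$, let $\Lambda = \sn(t)$ and
\[
P = \Lambda/(\Lambda \cap N) \cong (\Lambda + N)/N, \qquad Q = N/(\Lambda \cap N).
\]
Directly from the definitions,
\begin{equation}\label{eq:exp}
e(Q) = m - k = \lfloor m/2 \rfloor, \qquad e(P) > k - u \quad \text{if } \Lambda \not\sub \varpi^u M.
\end{equation}
The product of two elements of $N$ lies in $\varpi^{2k} M \sub \Lambda \cap N$. The product, in either order, of an element of $\Lambda$ and an element of $\Lambda \cap N$ also lies in $\Lambda \cap N$. So all operations descend to
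\[
(\Lambda + N)/(\Lambda \cap N) = P \oplus Q.
\]
The linear operations preserve $P$ and $Q$. The bilinear ones satisfy $PP \sub P$, $PQ + QP \sub Q$, and $QQ = 0$.

Let $\Der(P, Q)$ be the module of all $\varphi \in \Hom(P, Q)$ that commute with the linear operations and satisfy $\varphi(xx') = x\varphi(x') + \varphi(x)x'$ for the bilinear ones. Let $P_\flat$ be the quotient of $P$ by the span of the values of its operations. Let $Q^\flat \sub Q$ consist of the elements killed by all linear operations and by all left and right multiplications by $P$.
\end{nota}

\begin{prop}\label{prop:cell}
The cell $\lt^{-1}(t)$ is in bijection with $\Der(P, Q)$. Its cardinality is therefore a power of $q$, and it is divisible by $q^j$ if $e(P_\flat) \geq j$ and $e(Q^\flat) \geq j$.
\end{prop}
\begin{proof}
Consider the submodules $\Lambda'$ with $\Lambda' + N = \Lambda + N$ and $\Lambda' \cap N = \Lambda \cap N$. Since $m - 1 \geq k$, each of them contains $\varpi^m M$ but not $\varpi^{m-1} M$. So the cell consists of those $\Lambda'$ that are closed under the operations.

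The submodules $\Lambda'$ correspond to the complements of $Q$ in $P \oplus Q$, that is, to the graphs of the maps $\varphi \in \Hom(P, Q)$. A graph is stable under a linear operation if and only if $\varphi$ commutes with it. Since $QQ = 0$, we have
\[
(x + \varphi(x))(x' + \varphi(x')) = xx' + \bigl(x\varphi(x') + \varphi(x)x'\bigr).
\]
Thus the graph is closed under all operations if and only if $\varphi \in \Der(P, Q)$. Finally, $\Der(P, Q)$ contains $\Hom(P_\flat, Q^\flat)$, and \eqref{eq:hom} applies.
\end{proof}

\begin{lem}\label{lem:nil}
If $M$ is nilpotent of class at most $c$ then $e(P) \leq c \, e(P_\flat)$ and $e(Q) \leq c \, e(Q^\flat)$.
\end{lem}
\begin{proof}
Let $P_1 = P$ and let $P_{i+1}$ be spanned by the values of the operations of $P$ with one argument in $P_i$. Then $P_{c+1} = 0$. For $e = e(P_\flat)$ we have $\varpi^e P_1 \sub P_2$. Linearity in each argument gives $\varpi^e P_i \sub P_{i+1}$ by induction, so $\varpi^{ce} P = 0$.

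Let $\Sigma$ be the set of endomorphisms of $Q$ induced by the linear operations and the multiplications by $P$. Let $Q_i$ be the common kernel of all products of $i$ members of $\Sigma$, so that $Q_0 = 0$, $Q_1 = Q^\flat$, and $Q_c = Q$. Any such product of length $i$ maps $Q_{i+1}$ into $Q^\flat$. For $e = e(Q^\flat)$ this gives $\varpi^e Q_{i+1} \sub Q_i$, so $\varpi^{ce} Q = 0$.
\end{proof}

\section{The congruence and the pole at zero}\label{sec:main}

Let $j \geq 1$. We first treat flat structures, for which nilpotency is not needed.

\begin{lem}\label{lem:flat}
If $M$ is $2dj$-flat then $a_n(M) \equiv \gamma_d \pmod{q^j}$ for all $n \geq dj$.
\end{lem}
\begin{proof}
We use induction on $n$, for all such $M$ at once. For $dj \leq n \leq 2dj$ the assertion follows from Lemma~\ref{lem:ab}.

Let $n > 2dj$. The substructures of colength $n$ that are not contained in $\varpi M$ form a union of cells, and each of these cells has $k \geq m - k \geq j$. All operations take values in $\varpi^j M$. Hence $P_\flat$ maps onto $(\Lambda + \varpi^j M)/\varpi^j M$, and $e(P_\flat) \geq j$ because $\Lambda \not\sub \varpi M$. Moreover, an operation with an argument in $\varpi^{m-j} M \sub N$ takes its value in $\varpi^m M \sub \Lambda \cap N$. So the image of $\varpi^{m-j} M$ in $Q$ lies in $Q^\flat$, and $e(Q^\flat) \geq j$. By Proposition~\ref{prop:cell},
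\[
a_n(M) \equiv a_{n-d}(\varpi M) \pmod{q^j}.
\]
Since $n - d \geq dj$, the inductive hypothesis applies to $\varpi M$.
\end{proof}

\begin{lem}\label{lem:comm}
Let $M$ be nilpotent of class at most $c$, and let $M'$ be a substructure of colength $l$ that contains $\varpi^u M$. If $n \geq 2d(u + cj)$ then $a_n(M) \equiv a_{n-l}(M') \pmod{q^j}$.
\end{lem}
\begin{proof}
A substructure of colength $n$ has $k \geq \lfloor m/2 \rfloor \geq u + cj$. In particular $N \sub M'$, so those not contained in $M'$ form a union of cells. For each of these cells, \eqref{eq:exp} gives $e(P) \geq cj$ and $e(Q) \geq cj$. By Lemma~\ref{lem:nil} and Proposition~\ref{prop:cell}, its cardinality is divisible by $q^j$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\OO$ be any compact discrete valuation ring, and let $M$ be a nilpotent structure of rank $d$ and class at most $c$. Then $a_n(M) \equiv \gamma_d \pmod{q^j}$ for all $n \geq 6cd^2j$.
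\end{thm}
\begin{proof}
Put $r = 2dj$, $u = r(c-1)$, and
\[
M' = \sum_{i=1}^{c} \varpi^{r(c-i)} M_i.
\]
An operation with an argument in $\varpi^{r(c-i)} M_i$ takes its value in $\varpi^{r(c-i)} M_{i+1} \sub \varpi^r M'$. So $M'$ is an $r$-flat substructure. It contains $\varpi^u M$, and hence its colength $l$ is at most $du$. We have
\[
n \geq 6cd^2 j \geq 2d(u + cj), \qquad n - l \geq du + 2dcj \geq dj.
\]
By Lemmas~\ref{lem:comm} and~\ref{lem:flat}, $a_n(M) \equiv a_{n-l}(M') \equiv \gamma_d \pmod{q^j}$.
\end{proof}

\begin{cor}[Conjecture IV, $p$-adic form]\label{cor:padic}
Let $M$ be nilpotent and suppose that $Z_M(T)$ is rational, as it is in the standard cases in characteristic zero. Then $\zeta_M(s)$ has a simple pole at zero and \eqref{eq:conj} holds.
\end{cor}
\begin{proof}
The partial sums of the coefficients of $(1-T)Z_M(T)$ are the numbers $a_n(M)$, which tend to $\gamma_d$ in $\Z_p$. By Lemma~\ref{lem:abel}, $(1-T)Z_M(T)$ takes the value $\gamma_d$ at $T = 1$.
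\end{proof}

To reach the topological form we have to interchange the limits $q \to 1$ and $s \to 0$. This is possible because the order of the pole is now known.

\begin{thm}[Conjecture IV, topological form]\label{thm:top}
In the situation of Theorem~\ref{thm:denef}, suppose that $M$ is nilpotent. Then $\ztop(s)$ has a simple pole at zero with residue $(-1)^{d-1}/(d-1)!$.
\end{thm}
\begin{proof}
Fix a prime $\mathfrak p$, with residue field $\F_q$, at which Theorem~\ref{thm:denef}(1) holds and the reduction of each $V_i$ has the same Euler characteristic as $V_i(\C)$. Almost all primes qualify. By Grothendieck's trace formula there are finitely many $\alpha \in \C^\times$ and integers $m_{i\alpha}$ with
\[
\# V_i(\F_{q^f}) = \sum_\alpha m_{i\alpha} \alpha^f \quad (f \geq 1), \qquad \sum_\alpha m_{i\alpha} = \chi(V_i(\C)).
\]
After raising $q$ and all $\alpha$ to a common power, we may assume that the group $A$ they generate is free abelian. Choose a homomorphism $\log : A \to \C$ with $\exp \circ \log = \mathrm{id}$, and write $\alpha^z = \exp(z \log \alpha)$ for $\alpha \in A$. The functions $\alpha^z$ span a ring $R$ of entire functions. By the Vandermonde determinant, an element of $R$ that vanishes at all positive integers is zero. Put
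\[
G(z, T) = (1 - q^{-z})^d \sum_{i, \alpha} m_{i\alpha} \, \alpha^z \, W_i(q^z, T).
\]
Each Laurent coefficient of $G$ at $T = 1$ is an element of $R$ divided by a product of factors $1 - q^{az}$ with $a \neq 0$. Its values at the positive integers are governed by Corollary~\ref{cor:padic}, applied to the unramified extensions. Therefore, identically in $z$, the function $(1-T)G$ is regular at $T = 1$ and
\begin{equation}\label{eq:res}
(1-T) G(z, T) \big|_{T=1} = (1 - q^{-z})^d \prod_{i=1}^{d-1} (1 - q^{iz})^{-1}.
\end{equation}

Now use the coordinates $x = z \log q$ and $w$, where $T = \exp(-w)$. Near the origin, $1 - q^{az}T^b$ is a unit times $bw - ax$. Hence $wG = H/(w^h D)$, where $H(x, w)$ is holomorphic at the origin and $D(x, w)$ is a product of, say, $\delta$ linear forms with $D(1, 0) \neq 0$. For small $x \neq 0$ the function $wG$ is regular at $w = 0$. So $w^h$ divides $H$, and we may take $h = 0$.

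For all but finitely many $s$, Theorem~\ref{thm:denef}(3) shows that $G$ tends to $\ztop(s)$ as $x \to 0$ along the line $w = sx$. That is,
\[
H(x, sx) = x^{\delta+1} \bigl( s \, \ztop(s) D(1, s) + O(x) \bigr).
\]
Thus $H$ has no terms of degree at most $\delta$, and its homogeneous part $H_*$ of degree $\delta + 1$ satisfies $s \, \ztop(s) = H_*(1, s)/D(1, s)$. In particular $s \, \ztop(s)$ is regular at $s = 0$. By \eqref{eq:res}, its value there is
\[
\lim_{x \to 0} \frac{H(x, 0)}{x D(x, 0)} = \lim_{x \to 0} \frac{(1 - \exp(-x))^d}{x \prod_{i=1}^{d-1} (1 - \exp(ix))} = \frac{(-1)^{d-1}}{(d-1)!}. \qedhere
\]
\end{proof}

\section{Lie algebras and nilpotent groups}\label{sec:groups}

For a Lie algebra, the inner automorphisms permute the cells and supply further powers of $p$. This allows us to weaken the nilpotency assumption considerably. Recall that an ideal $\mathfrak b$ is \emph{perfect} if $[\mathfrak b, \mathfrak b] = \mathfrak b$.

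\begin{thm}\label{thm:lie}
Suppose that $K$ has characteristic zero. Let $M$ be a Lie algebra of rank $d$ over $\OO$ such that $M \otimes K$ has no nonzero proper perfect ideal; for example, $M \otimes K$ may be solvable or simple. Then the number of subalgebras of index $q^n$ tends to $\gamma_d$ in $\Z_p$, and the subalgebra zeta function satisfies \eqref{eq:conj}.
\end{thm}
\begin{proof}
Fix $j \geq 1$ and put $u = 2dj$. The subalgebra $\varpi^u M$ is $u$-flat. By Lemma~\ref{lem:flat}, it suffices to show that, for large $n$, the number of subalgebras of colength $n$ not contained in $\varpi^u M$ is divisible by $q^j$. The last assertion then follows as in Corollary~\ref{cor:padic}.

The automorphisms of $M$ that are trivial modulo $\varpi$ form a pro-$p$ group $\mathcal G$, which permutes the cells. Call the union of an orbit of cells a \emph{block}. By Proposition~\ref{prop:cell}, the cardinality of a block is a power of $p$. For large $n$ the set to be counted is a union of blocks. So if the claim fails, there are subalgebras $\Lambda_i = \sn(t_i) \not\sub \varpi^u M$, with depths $m_i \to \infty$, whose blocks have fewer than $q^j$ elements. Write $P_i$, $Q_i$, $k_i$ for the data attached to their cells.

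Passing to a subsequence, we may assume that for each $h$ the module $\Lambda_i + \varpi^h M$ is eventually constant. Let $B$ be the intersection of these eventual values. It is closed under the bracket and, by compactness,
\[
\Lambda_i + \varpi^h M = B + \varpi^h M \qquad \text{for } i \text{ large in terms of } h.
\]
Taking $h = u$ shows that $B \neq 0$. If $B$ contained some $\varpi^h M$, then so would $\Lambda_i$ for large $i$, by Nakayama's lemma. This contradicts $m_i \to \infty$. Hence $\mathfrak b = B \otimes K$ is nonzero and proper.

For $x \in M$, the automorphism $\exp(p^2 \ad x)$ lies in $\mathcal G$. It permutes the cells of the $i$th block in cycles whose lengths are powers of $p$ less than $q^j$. So $\exp(q^j p^2 \ad x)$ preserves every $\Lambda_i + \varpi^{k_i} M$, and therefore $B$. Taking the logarithm, we see that $\ad x$ preserves $\mathfrak b$. Thus $\mathfrak b$ is an ideal, and by assumption it is not perfect.

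Choose a linear form $\theta : M \to \OO$ that vanishes on $[B, B]$ but not on $B$. For each $h$ and all large $i$, it induces a map $(P_i)_\flat \to \OO/\varpi^h$ whose image is that of $\theta(B)$. Hence $e((P_i)_\flat) \to \infty$. On the other hand, inner derivations give an exact sequence
\[
0 \longrightarrow Q_i^\flat \longrightarrow Q_i \longrightarrow \Der(P_i, Q_i).
\]
The last term has length less than $j$, so $e(Q_i^\flat) \geq \lfloor m_i/2 \rfloor - j \to \infty$. By Proposition~\ref{prop:cell}, the cells have unbounded cardinality. This is a contradiction.
\end{proof}

\begin{rem}
The exceptional Euler factor of $\mathfrak{sl}_2(\Z)$ provides a check. By \cite{dST},
\[
Z_{\mathfrak{sl}_2(\Z_2)}(T) = \frac{1 + 6T^2 - 8T^3}{(1-T)(1-2T)(1-2T^2)(1-4T^2)}.
\]
Multiplying by $1 - T$ and setting $T = 1$ gives $1/3$, which is $\gamma_3$ for $q = 2$.
\end{rem}

For almost all $p$, the next statement follows from Theorem~\ref{thm:main} and the Lie correspondence of \cite{GSS}. To cover every prime we form the cells in the group itself.

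\begin{thm}\label{thm:group}
Let $G$ be a finitely generated torsion-free nilpotent group of Hirsch length $d \geq 1$, and let $p$ be any prime. The number of subgroups of index $p^n$ and the number of normal subgroups of index $p^n$ both tend to $\prod_{i=1}^{d-1}(1-p^i)^{-1}$ in $\Z_p$. In particular, a single Euler factor of either zeta function determines $d$.
\end{thm}
\begin{proof}
Replace $G$ by its pro-$p$ completion, which does not change the counts. This is a torsion-free nilpotent $p$-adic analytic group of dimension $d$, say of class $c$, and roots in it are unique. Fix $j \geq 1$ and put $r = 2dj$. We use the correspondence between uniform groups and powerful Lie lattices \cite[Chapters~4, 9]{DDMS}.

Take an open normal uniform subgroup, and let $L_i$ be the intersection of its Lie lattice with the $i$th term of the lower central series of the Lie algebra of $G$. Then $L = \sum_{i=1}^c p^{r(c-i)} L_i$ satisfies $[L, L] \sub p^r L$ and $(\Ad g - 1) L \sub p^r L$ for all $g \in G$. So $V = \exp L$ is an open normal uniform subgroup. The group $V_i = \exp(p^i L)$ is the set of $p^i$th powers in $V$, and its cosets in $V$ correspond to the additive cosets of $p^i L$. We have
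\[
[V_i, V_i] \sub V_{2i}, \qquad [G, V_i] \sub V_{i+r}, \qquad V/V_r \cong (\Z/p^r)^d.
\]

The depth of an open subgroup $H$ is the least $m$ with $V_m \sub H$; it tends to infinity with the index. For $m \geq 2$ put $k = \lceil m/2 \rceil$ and $N = V_k$, and define cells by fixing $m$, $HN$, and $H \cap N$. Let $P = HN/N$ and $Q = N/(H \cap N)$. The group $Q$ is abelian of exponent $p^{m-k}$. The members of the cell of $H$ correspond to the complements of $Q$ in $HN/(H \cap N)$, hence to the cocycles $Z^1(P, Q)$. If $H$ is normal, then $HN/(H \cap N) = P \times Q$, and the normal members correspond to the $G$-equivariant homomorphisms $P \to Q$.

Put $F = H$ when counting all subgroups and $F = G$ when counting normal ones. In both cases the relevant members of the cell are parametrized by a $p$-group that contains $\Hom(P_\flat, Q^\flat)$, where $P_\flat = P/[P, F]$ and $Q^\flat = Q^F$.

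Suppose that $H \not\sub V$. By uniqueness of roots, $P$ has exponent greater than $p^k$. The series $P \supseteq [P, F] \supseteq [[P, F], F] \supseteq \cdots$ has at most $c$ nontrivial factors, and the exponent of each divides that of $P_\flat$. The argument of Lemma~\ref{lem:nil} applies to $Q$, with the operators $g - 1$ for $g \in F$. Hence $P_\flat$ and $Q^\flat$ have exponent at least $p^j$ once $m \geq 2cj$. For large index, such subgroups therefore contribute zero modulo $p^j$.

It remains to count the subgroups of index $p^n$ in $V$, or those among them that are normal in $G$. We show by induction that either number is congruent to $\gamma_d$ modulo $p^j$ for $n \geq dj$, where now $q = p$. If $n \leq r$, each such subgroup contains $V_r$ and so is normal in $G$; there are $b_n$ of them, and Lemma~\ref{lem:ab} applies. Let $n > r$ and $H \not\sub V_1$, so that $k \geq m - k \geq j$. Then $P_\flat$ maps onto $HV_j/V_j$, and $Q^\flat$ contains the image of $V_{m-j}$. Both of the latter groups have exponent $p^j$, so these subgroups again contribute zero. The remaining ones have index $p^{n-d}$ in $V_1$, which has the same properties as $V$, and the induction goes through.
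\end{proof}

\section{The failure of certain companion conjectures}\label{sec:false}

Let $\mathcal A$ be a unital algebra of matrices over a number field, and let $\mathcal S$ be a semisimple complement of its radical. The semi-simplification conjecture \cite[Conjecture~E]{Ros2} predicts, in particular, that at almost all places the submodule zeta functions of $\mathcal A$ and $\mathcal S$ have poles of the same order at zero. If $\mathcal S$ consists of the scalars, this follows from Corollary~\ref{cor:padic}. It fails already for $\mathcal S = \Q \times \Q$.

\begin{prop}\label{prop:ss}
Let $\mathcal S$ be spanned by the two projections of $\Q^3 \oplus \Q^3$. Let $\mathcal A$ be spanned by $\mathcal S$ and the maps $(v, v') \mapsto (0, v)$ and $(v, v') \mapsto (0, Av)$, where $A = \diag(0, 1, 2)$. At every odd prime, the submodule zeta function of the $\Z$-span of these generators has a pole at zero of order $3$ for $\mathcal A$, and of order $2$ for $\mathcal S$.
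\end{prop}
\begin{proof}
For $\mathcal S$ the zeta function is $Z_{\OO^3}(T)^2$, which has a double pole at $T = 1$. A submodule for $\mathcal A$ is a pair of lattices $\Lambda', \Lambda \sub \OO^3$ with $\Lambda' + A\Lambda' \sub \Lambda$. Summing over $\Lambda'$ first gives
\[
Z(T) = Z_{\OO^3}(T) \sum_{\Lambda \sub \OO^3} T^{2\ell(\OO^3/\Lambda) + w(\Lambda)}, \qquad w(\Lambda) = \ell\bigl((\Lambda + A\Lambda)/\Lambda\bigr).
\]
Fix representatives of $K/\OO$, including $0$, and put $\beta(x) = \max\{0, -\val x\}$. Every lattice in $K^3$ is uniquely of the form
\[
\Lambda = \diag(\varpi^{a_1}, \varpi^{a_2}, \varpi^{a_3}) \, g \, \OO^3, \qquad g = \begin{pmatrix} 1 & x & z \\ 0 & 1 & y \\ 0 & 0 & 1 \end{pmatrix},
\]
where $a_i \in \Z$ and $x, y, z$ are representatives. It lies in $\OO^3$ if and only if $a_1 \geq \max\{\beta(x), \beta(z)\}$, $a_2 \geq \beta(y)$, and $a_3 \geq 0$.

The diagonal factor commutes with $A$. So $w(\Lambda)$ is the largest value of $\beta$ on the minors of $g^{-1}Ag - A$. This matrix is strictly upper triangular, with entries $-x$, $-y$ next to the diagonal and $xy - 2z$ in the corner. Since $p$ is odd, $w(\Lambda) = \max\{\beta(x) + \beta(y), \beta(z)\}$.

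The number of representatives with $\beta = i$ is $\nu_i$, where $\nu_0 = 1$ and $\nu_i = q^i - q^{i-1}$ for $i > 0$. Hence
\[
Z(T) = \frac{Z_{\OO^3}(T) F(T)}{(1 - T^2)^3}, \qquad F(T) = \sum_{i, j, l \geq 0} \nu_i \nu_j \nu_l \, T^{2\max\{i, l\} + 2j + \max\{i+j, l\}}.
\]
The products $\nu_i \nu_j \nu_l$ tend to zero $p$-adically. By Lemma~\ref{lem:abel}, we may compute $F(1)$ and $F'(1)$ by summing in $\Z_p$, in any order. There we have
\[
\sum_i \nu_i = 0, \qquad \sum_i \nu_i q^i = \frac{1}{q+1}, \qquad \sum_l \nu_l \max\{b, l\} = \sum_{h \geq b} \sum_{l > h} \nu_l = \frac{q^b}{q-1}.
\]
The first identity gives $F(1) = 0$. It also shows that the first two terms of the exponent contribute nothing to $F'(1)$, because each omits one of the three indices. The other two identities give
\[
F'(1) = \frac{1}{(q-1)(q+1)^2} \neq 0.
\]
So the pole of $Z(T)$ at $T = 1$ has order $1 + 3 - 1 = 3$.
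\end{proof}

We turn to the predictions that $\ztop(s)$ has degree $-d$ and that its zeros lie in the strip $0 < \operatorname{Re} s < d - 1$ \cite[Conjectures~I, III]{Ros1}.

Let $\Phi(y)$ be a $6 \times 6$ matrix of integral linear forms in $y = (y_1, y_2, y_3)$ such that $\det \Phi = 0$ is a smooth plane sextic $C$. A general matrix has this property by Bertini's theorem, since the matrices of corank at least two have codimension four. Note that $\chi(C(\C)) = -18$. For $\kappa \in \{1, 2\}$ put $a = 6\kappa$ and
\[
\Psi = \Phi \quad (\kappa = 1), \qquad \Psi = \begin{pmatrix} 0 & -\Phi^{t} \\ \Phi & 0 \end{pmatrix} \quad (\kappa = 2).
\]
Define $\omega_1, \ldots, \omega_a : \Z^a \to \Z^3$ by $y \cdot \omega_i(v) = (\Psi(y) v)_i$. Extend them by zero to endomorphisms of $M^{(\kappa)} = \Z^a \oplus \Z^3$. They span an algebra of square zero. For $\kappa = 2$ the matrix $\Psi$ is alternating, and the invariant submodules are the ideals of a Lie ring of class two. In that case the local formula in the proof below is due to Voll \cite{Voll1}, whose method we follow.

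\begin{lem}\label{lem:curve}
The topological submodule zeta function of $M^{(\kappa)}$ is
\[
\frac{2 \bigl( (3(a + 1 - \kappa) - 18\kappa) s - 3(a+1) \bigr)}{((a+3)s - 3a) \, ((a+1)s - a - 2) \, ((a+2)s - 2a - 2) \, ((a+1-\kappa)s - a - 1) \prod_{i=0}^{a-1}(s - i)}.
\]
\end{lem}
\begin{proof}
Assume that $C$ has smooth reduction at $p$. For a lattice $\Lambda \sub \OO^3$ let $\Lambda^* = \bigcap_i \omega_i^{-1}(\Lambda) \sub \OO^a$. A submodule that meets $\OO^3$ in $\Lambda$ is invariant if and only if its projection to $\OO^a$ lies in $\Lambda^*$. For a given projection there are $|\OO^3/\Lambda|^a$ such submodules. Thus, as in \cite[Lemma~6.1]{GSS},
\[
Z(T) = Z_{\OO^a}(T) \sum_{\Lambda} (q^a T)^{\ell(\OO^3/\Lambda)} \, T^{\ell(\OO^a/\Lambda^*)}.
\]

There are a basis $y, y', y''$ of the dual of $\OO^3$ and integers $r_0, r_1, r_2 \geq 0$ such that $\Lambda$ is defined by the vanishing of $y$, $y'$, $y''$ modulo $\varpi^{r_0 + r_1 + r_2}$, $\varpi^{r_0 + r_2}$, $\varpi^{r_0}$, respectively. Modulo $\varpi$, the matrices $\Psi(y)$ and $\Psi(y')$ have no common nonzero null vector, since the reduction of $C$ contains no line. Hence $\Lambda^* \sub \varpi^{r_0 + r_2} \OO^a$. By smoothness, $\Phi(y)$ has corank at most one modulo $\varpi$. It follows that
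\[
\ell(\OO^a/\Lambda^*) = a(r_0 + r_1 + r_2) - \kappa \min\{r_1, \val \det \Phi(y)\}.
\]

Put $\theta = 1 + q^{-1} + q^{-2}$ and fix $(r_0, r_1, r_2)$. If $r_1 = 0$, the number of lattices is $1$ for $r_2 = 0$ and $\theta q^{2r_2}$ for $r_2 > 0$. If $r_1 > 0$, then $\Lambda$ determines $y$ as a point of $\mathbb P^2(\OO/\varpi^{r_1})$. Each point comes from one lattice for $r_2 = 0$, and from $(1 + q^{-1}) q^{2r_2}$ lattices for $r_2 > 0$. There are $\theta q^{2r_1}$ points in all. For $1 \leq h \leq r_1$, Hensel's lemma shows that $\# C(\F_q) \, q^{h - 1 + 2(r_1 - h)}$ of them satisfy $\val \det \Phi(y) \geq h$. With
\[
X_0 = q^{3a} T^{a+3}, \quad X_1 = q^{a+2} T^{a+1}, \quad X_2 = q^{2a+2} T^{a+2}, \quad Y = q^{a+1} T^{a+1-\kappa},
\]
summing the geometric series gives
\[
Z(T) = \frac{Z_{\OO^a}(T)}{1 - X_0} \left( 1 + \frac{\theta X_2}{1 - X_2} + \frac{1 + q^{-1} X_2}{(1 - X_1)(1 - X_2)} \Bigl( \theta X_1 + \# C(\F_q) \frac{(1 - T^\kappa) Y}{q(1 - Y)} \Bigr) \right).
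\]
This expression has the form required in Theorem~\ref{thm:denef}, with $d = a + 3$. Multiply by $(1 - q^{-1})^{d}$, set $T = q^{-s}$, replace $\# C(\F_q)$ by $-18$, and let $q \to 1$.
\end{proof}

\begin{thm}\label{thm:false}
There is a nilpotent algebra of $9 \times 9$ integer matrices whose topological submodule zeta function has degree $-10$. There is a nilpotent Lie ring of rank $15$ whose topological ideal zeta function vanishes at $s = -13$.
\end{thm}
\begin{proof}
In Lemma~\ref{lem:curve}, the numerator is $-42$ for $\kappa = 1$ and $-6(s + 13)$ for $\kappa = 2$. The denominator has degree $a + 4$ and no negative root.
\end{proof}

\begin{rem}
In both examples the residue at zero is $(-1)^a/(a+2)!$, in agreement with Theorem~\ref{thm:top}. They say nothing about the degree or the zeros of topological \emph{subalgebra} zeta functions.

We also leave open whether every subobject zeta function has a pole at zero \cite[Conjecture~II]{Ros1}, beyond the cases of Corollary~\ref{cor:padic} and Theorem~\ref{thm:lie}. Proposition~\ref{prop:cell} holds for all structures, so modulo any fixed power of $q$ only cells of bounded cardinality matter. In general such cells occur at arbitrarily large depth outside a given flat substructure. The question is whether their contributions can ever remove the pole altogether.
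\end{rem}

\begin{thebibliography}{99}

\bibitem{DL} J. Denef and F. Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992), 705--720.

\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann, and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{dSG} M. du Sautoy and F. Grunewald, \emph{Analytic properties of zeta functions and subgroup growth}, Ann. of Math. (2) \textbf{152} (2000), 793--833.

\bibitem{dST} M. du Sautoy and G. Taylor, \emph{The zeta function of $\mathfrak{sl}_2$ and resolution of singularities}, Math. Proc. Cambridge Philos. Soc. \textbf{132} (2002), 57--73.

\bibitem{GJK} J. Gonz\'alez-S\'anchez, A. Jaikin-Zapirain, and B. Klopsch, \emph{The representation zeta function of a FAb compact $p$-adic Lie group vanishes at $-2$}, Bull. Lond. Math. Soc. \textbf{46} (2014), 239--244.

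\bibitem{GSS} F. J. Grunewald, D. Segal, and G. C. Smith, \emph{Subgroups of finite index in nilpotent groups}, Invent. Math. \textbf{93} (1988), 185--223.

\bibitem{Hall} P. Hall, \emph{A contribution to the theory of groups of prime-power order}, Proc. London Math. Soc. (2) \textbf{36} (1934), 29--95.

\bibitem{HK} E. Hrushovski and D. Kazhdan, \emph{Integration in valued fields}, Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 261--405.

\bibitem{Ros1} T. Rossmann, \emph{Computing topological zeta functions of groups, algebras, and modules, I}, Proc. Lond. Math. Soc. (3) \textbf{110} (2015), 1099--1134.

\bibitem{Ros2} T. Rossmann, \emph{Enumerating submodules invariant under an endomorphism}, Math. Ann. \textbf{368} (2017), 391--417.

\bibitem{Ros3} T. Rossmann, \emph{A framework for computing zeta functions of groups, algebras, and modules}, Algorithmic and experimental methods in algebra, geometry, and number theory, Springer, 2017, 561--586.

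\bibitem{Voll1} C. Voll, \emph{Zeta functions of groups and enumeration in Bruhat--Tits buildings}, Amer. J. Math. \textbf{126} (2004), 1005--1032.

\bibitem{Voll2} C. Voll, \emph{Ideal zeta functions associated to a family of class-$2$-nilpotent Lie rings}, Q. J. Math. \textbf{71} (2020), 959--980.

\bibitem{Yin} Y. Yin, \emph{Integration in algebraically closed valued fields with sections}, Ann. Pure Appl. Logic \textbf{164} (2013), 1--29.

\end{thebibliography}

\end{document}
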